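\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[round]{natbib}
\usepackage{parskip,amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\epsilon}
\newcommand{\beps}{\bar\epsilon}
\newcommand{\Ts}{T^\star}
\newcommand{\SR}{\textsc{SwapRegret}}

\title{Tight Lower Bounds on Swap Regret in Extensive-Form Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
In an extensive-form game of size $m$, average swap regret $\eps$ can be achieved in $(m/\eps)^{O(1/\eps)}$ rounds. The best known lower bound, due to \citet{DFGSZ}, is $\exp(\Omega(\min\{m^{1/14},\eps^{-1/6}\}))$. We improve it to $\exp(\Omega(\min\{m^{1/2},\eps^{-1}\}))$, and we show that the optimal number of rounds is $m^{\Theta(1/\eps)}$ whenever $\eps\ge m^{-1/2+\gamma}$ for a constant $\gamma>0$. For fixed $\eps$ with $2/\eps$ not an integer, we find the exact exponent: the answer is $m^{\lfloor 2/\eps\rfloor}$, up to logarithmic factors. The lower bounds use oblivious adversaries and hold already in single-stage Bayesian games, which answers a question of \citet{DFGSZ}. We also obtain tight lower bounds for normal-form swap regret and for multi-class calibration.
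\end{abstract}

\section{Introduction}

A learner has low {\em swap regret} if no rule for replacing each of its strategies by another would have gained it much in hindsight. When every player in a game has low swap regret, the average play is close to satisfying the constraints of a normal-form correlated equilibrium \citep{Aumann,BM}. In extensive-form games the number of pure strategies can be exponential in the size $m$ of the game tree, so the classical algorithms need exponentially many rounds.

\citet{PR} and \citet{DDFG} showed that $(m/\eps)^{O(1/\eps)}$ rounds suffice for average swap regret $\eps$. \citet{DFGSZ} then ruled out $\mathrm{poly}(m,1/\eps)$ rounds, by a lower bound that was later incorporated into \citet{ADFGSZ}. Their bound does not grow with $m$ when $\eps$ is fixed. It is therefore consistent with an algorithm that takes $\mathrm{poly}(m)\cdot\exp(\eps^{-1/6})$ rounds. We show that the power of $m$ must grow linearly in $1/\eps$, as it does in the known algorithms. Table~\ref{tab:bounds} compares the bounds.

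\begin{table}[htp]
\centering
\begin{tabular}{@{}lll@{}}
\bf Number of rounds & \bf Range & \bf Reference\\
\toprule
at most $(m/\eps)^{O(1/\eps)}$ & all $m,\eps$ & \citet{PR,DDFG}\\
at least $\exp(\Omega(\min\{m^{1/14},\eps^{-1/6}\}))$ & large $m$, small $\eps$ & \citet{DFGSZ}\\
\midrule
at least $\exp(\Omega(\min\{m^{1/2},\eps^{-1}\}))$ & large $m$, small $\eps$ & Theorem~\ref{th:main}\\
$m^{\Theta(1/\eps)}$ & $m^{-1/2+\gamma}\le\eps\le1/130$ & Theorem~\ref{th:main}\\
$\widetilde\Theta(m^{\lfloor 2/\eps\rfloor})$ & $\eps$ fixed, $2/\eps\notin\mathbb Z$ & Theorem~\ref{th:exact}\\
\bottomrule
\end{tabular}
\caption{Rounds needed for average swap regret $\eps$ in the hardest decision problem of size $m$, with utilities in $[-1,1]$.}\label{tab:bounds}
\end{table}

\begin{theorem}[Main theorem, informal]
Swap regret minimization in extensive-form games requires $\exp(\Omega(\min\{\sqrt m,1/\eps\}))$ rounds. If $\eps\ge m^{-1/2+\gamma}$, it requires $m^{\Omega(1/\eps)}$ rounds, which is optimal. Both statements hold in single-stage Bayesian games with two actions per type.
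\end{theorem}

Thus the logarithm of the optimal number of rounds is now known up to a constant factor for $\eps\ge m^{-1/2+\gamma}$, and up to a factor $O(\log m)$ for $\eps\ge m^{-1/2}$. For much smaller $\eps$ we improve the lower bound from $\exp(\Omega(m^{1/14}))$ to $\exp(\Omega(\sqrt m))$, but we do not have a matching upper bound.

\section{Preliminaries}

\paragraph{Tree-form decision problems.}
A player in a perfect-recall extensive-form game faces a rooted tree of {\em decision points}, where it chooses an action, and {\em observation points}, where the environment chooses. Let $m$ be the number of leaves. A pure strategy is represented by the vector in $\{0,1\}^m$ that marks the leaves consistent with the player's choices. The set of these vectors is $\cX$, so $|\cX|\le2^m$.

In a {\em single-stage Bayesian game}, the player observes a type $j\in J$ and then picks one of $A$ actions. Here $m=A|J|$, and we identify $\cX$ with $[A]^J$. Every function of the form $c+\sum_jf_j(x_j)$ is linear in the tree-form representation.

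\paragraph{Swap regret.}
In round $t=1,\dots,T$, the learner picks $\pi^t\in\Delta(\cX)$ and then observes a linear utility function $u^t:\cX\to[-1,1]$. Its average swap regret is
\[
\SR(T)=\max_{\phi:\cX\to\cX}\ \frac1T\sum_{t=1}^T\E_{x\sim\pi^t}\bigl[u^t(\phi(x))-u^t(x)\bigr].
\]
An {\em oblivious} adversary draws $u^1,\dots,u^T$ from a distribution that does not depend on the learner. Learners may be randomized, may know $T$, and have unlimited computation. We write $\Ts(\cX,\eps)$ for the least $T$ at which some learner has expected swap regret at most $\eps$ against every oblivious adversary. We write $\Ts(m,\eps)$ for the maximum of $\Ts(\cX,\eps)$ over tree-form decision problems with at most $m$ leaves.

\section{Previous Bounds on Swap Regret}

\subsection{Normal-form games}
With $N$ actions, the algorithm of \citet{BM} takes $O(N\log N/\eps^2)$ rounds, and those of \citet{PR} and \citet{DDFG} take $(\log N/\eps)^{O(1/\eps)}$ rounds. The latter two papers also prove lower bounds, using adversaries that traverse a tree. For large $N$, these are $\exp(\Omega(1/\eps))$ and $\exp(\Omega(\eps^{-1/5}))$ respectively. Neither grows with $N$.

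\subsection{Extensive-form games and tree-form strategy sets}
Normal-form upper bounds apply to a tree-form problem with $N=|\cX|$. Lower bounds do not transfer directly, because the utilities must be linear in $m$ coordinates. \citet{DFGSZ} transfer the lower bound of \citet{DDFG} by encoding actions as nearly orthogonal random vectors.

To determine the exact exponent we need the upper bound with precise constants. The following is the algorithm and telescoping argument of \citet{DDFG} and \citet{PR}. Our only change is to add a component that never moves, which saves one level of their tree.

\begin{proposition}\label{prop:upper}
Let $L,H\ge2$ be integers and $T=H^{L-1}$. On any finite strategy set $\cX$, there is a learner that guarantees
\[
\SR(T)\le\frac2L+\sqrt{\frac{2\ln|\cX|}{H}}
\]
for all utilities with values in $[-1,1]$.
\end{proposition}

\begin{proof}
Let $\eta=\sqrt{2\ln|\cX|/H}$. Over $H$ steps, exponential weights on $\cX$ has average external regret at most $\eta$ \citep[Theorem~2.2]{CBL}. Arrange the rounds as the leaves of an $H$-ary tree of depth $L-1$. For a vertex $v$, let $\bar u_v$ be the average utility function over the rounds below $v$. Let $M_j$ be the average of $\max_x\bar u_v(x)$ over the vertices of depth $j$, and set $M_{-1}=-1$.

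The learner plays the uniform mixture of components $0,\dots,L-1$. Component $0$ always plays the same strategy. For $j\ge1$, component $j$ restarts exponential weights at each vertex of depth $j-1$. It takes one step per child $v$, keeps its distribution fixed on the rounds below $v$, and then updates with $\bar u_v$.

Component $j$ earns at least $M_{j-1}-\eta$ on average. It is constant below each vertex of depth $j$, so after any deviation it earns at most $M_j$. The swap regret is therefore at most
\[
\frac1L\sum_{j=0}^{L-1}(M_j-M_{j-1}+\eta)\le\frac2L+\eta.\qedhere
\]
\end{proof}

For $\eps\le1$, taking $L=\lceil4/\eps\rceil$ and $H=\lceil8m/\eps^2\rceil$ gives
\begin{equation}\label{eq:upper}
\Ts(m,\eps)\le\lceil8m/\eps^2\rceil^{4/\eps}.
\end{equation}

\section{Main Result}\label{sec:main}

\begin{theorem}[Main theorem]\label{th:main}
Let $\eps>0$, put $\beps=\max\{\eps,m^{-1/2}\}$, and assume $\beps\le1/130$. There is a single-stage Bayesian strategy set $\cX$, with two actions per type and at most $m$ leaves, such that
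\[
\Ts(\cX,\eps)>\bigl(1+\beps\sqrt m\bigr)^{\lfloor1/(130\beps)\rfloor}.
\]
In particular, $\Ts(m,\eps)\ge2^{\min\{\sqrt m,\,1/\eps\}/260}$. For every constant $\gamma>0$ and all $\eps\in[m^{-1/2+\gamma},1/130]$, we have $\Ts(m,\eps)=m^{\Theta(1/\eps)}$, with implied constants depending only on $\gamma$.
\end{theorem}

The theorem follows from the next proposition by choosing parameters.

\begin{proposition}\label{prop:cube}
Let $L\ge1$ and $H\ge2$ be integers, and let $R=\lceil8\ln(9H)\rceil$. There is a single-stage Bayesian strategy set with two actions per type and $144L^2HR$ leaves with the following property. For every $T\le H^L$, an oblivious adversary forces every learner to have $\E[\SR(T)]\ge1/(128L)$.
\end{proposition}

Informally, a strategy is a set of items, each of which has a small price. The rounds are the leaves of a tree, each node of the tree names a few random items, and a round rewards the items named on its path. All rounds from a given time $s$ onward lie below just $LH$ nodes that the learner has not yet seen. In hindsight, a strategy that was played at time $s$ can buy the items named by those nodes. This purchase pays off in {\em every} round from $s$ on, however the learner chooses to reuse the strategy.

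Tree-structured adversaries go back to \citet{DDFG} and \citet{PR}, and \citet{Peng} places a random outcome at each node to prove a calibration lower bound. The use of the learner's inability to guess unseen random labels is also central to \citet{DFGSZ}. The new ingredients here are the deviation just described and its analysis by resampling the round.

\paragraph{The tree of rounds.}
Fix $L\ge1$, $H\ge2$ and $T\le H^L$. Take the complete $H$-ary tree of depth $L$, number its leaves $1,\dots,H^L$ from left to right, and identify round $t$ with leaf $t$. By a {\em node} we mean a vertex other than the root. Let $t[\ell]$ be the ancestor of $t$ at depth $\ell$, so that $t[0]$ is the root and $t[L]=t$. Let $b(v)$ be the first leaf below $v$. Define the set of nodes that are {\em fresh} at time $s$ by
\[
F_s=\{v:b(v)\ge s\},
\]
and let $C_s$ consist of the nodes of $F_s$ whose parent is not in $F_s$.

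\begin{lemma}\label{lem:cover}
The subtrees rooted at the nodes of $C_s$ partition $F_s$, and their leaves are exactly the leaves $t\ge s$. The set $C_s$ has at most $H$ nodes at each depth, so $|C_s|\le LH$.
\end{lemma}

\begin{proof}
The set $F_s$ is closed under taking descendants, and a leaf $t$ belongs to it exactly when $t\ge s$. This gives the first claim. The parent of a node in $C_s$ is either the root or has both a leaf smaller than $s$ and a leaf at least $s$. In both cases it is an ancestor of $s$, and there is one such ancestor at each depth.
\end{proof}

All our adversaries give the nodes independent, uniformly random labels $g_v$ from some finite set. Their move in round $t$ depends only on $g_{t[1]},\dots,g_{t[L]}$. Let $\omega$ consist of all the labels and the learner's random bits, and consider the following experiment.
\begin{enumerate}
\item Draw $\omega$. Independently draw $t$ uniformly from $[T]$, and then draw $x\sim\pi^t$.
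\item Draw $s$ from the conditional distribution of $t$ given $(\omega,x)$, independently of $t$.
\end{enumerate}

\begin{lemma}\label{lem:resample}
In this experiment:
\begin{enumerate}
\item[(a)] Given $(t,x)$, the labels of the nodes in $F_t$ are independent and uniform. Given $(s,x)$, the same is true of the nodes in $F_s$.
\item[(b)] $\Pr[t\ge s\mid x]\ge1/2$.
\item[(c)] If $x'\in\cX$ is any function of $(\omega,x,s)$, then $\E[\SR(T)]\ge\E[u^t(x')-u^t(x)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
No node of $F_t$ is an ancestor of a round before $t$. Hence $\pi^t$ is a function of the learner's random bits and the labels outside $F_t$. This proves the first half of (a). The second half follows because $(\omega,x,s)$ and $(\omega,x,t)$ have the same distribution.

Given $(\omega,x)$, the rounds $s$ and $t$ are independent and identically distributed, which proves (b). Their conditional independence also gives
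\[
\E[u^t(x')-u^t(x)\mid\omega,x]\le\max_{y\in\cX}\E[u^t(y)-u^t(x)\mid\omega,x].
\]
For fixed $\omega$, the expectation of the right side over $x$ is exactly $\SR(T)$. This proves (c).
\end{proof}

\paragraph{Extensive-form game instances.}
Let $k=72L^2H$. The types, which we call items, are the pairs in $[R]\times[k]$. For each item the learner either buys it or does not. A pure strategy is thus a set $x\subseteq[R]\times[k]$, and the decision problem has $2Rk=144L^2HR$ leaves.

\paragraph{The adversarial environment.}
The label $g_v$ is uniform in $[k]^R$. It names the $R$ items
\[
S_v=\{(r,g_v[r]):r\in[R]\}.
\]
With the price $\kappa=1/(9LH)$, define
\[
w^t(x)=\sum_{\ell=1}^L|x\cap S_{t[\ell]}|-\kappa|x|,\qquad u^t=\frac{w^t}{8RL}.
\]
Since $\kappa Rk=8RL$, we have $-8RL\le w^t\le RL$. So $u^t$ is a linear utility function with values in $[-1,1]$.

\paragraph{Analysis.}
Call $x$ {\em sparse} if $|x|\le Rk/4$, and {\em dense} otherwise. A dense strategy pays too much, and we will replace it by the empty set. A sparse strategy will buy the items of fresh nodes.

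There is one complication. The strategy may by chance already own most items of some node in $C_s$, and the learner could choose to reuse it only below that node. In that case we pass to the children of the node, and so on down the tree.

Formally, say that $x$ {\em blocks} $v$ if $|x\cap S_v|>R/2$. Let $Y=Y(\omega,x,s)$ be the set of unblocked nodes $v\in F_s$ such that every proper ancestor of $v$ in $F_s$ is blocked. Let $B$ be the event that some leaf in $F_s$ is blocked together with all of its ancestors in $F_s$. Outside $B$, every leaf $t\ge s$ satisfies $t[\ell]\in Y$ for some $\ell$.

\begin{lemma}\label{lem:branch}
For sparse $x$, we have $\E[\,|Y|\mid s,x]\le\frac98LH$ and $\Pr[B\mid s,x]\le\frac18$.
\end{lemma}

\begin{proof}
Condition on $(s,x)$. By Lemma~\ref{lem:resample}(a), the nodes of $F_s$ are blocked independently. For such a node, $|x\cap S_v|$ is a sum of $R$ independent Bernoulli variables with total mean $|x|/k\le R/4$. By Hoeffding's inequality, the node is blocked with probability at most $e^{-R/8}\le q$, where $q=1/(9H)$.

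A node $i$ levels below a member of $C_s$ can lie in $Y$ only if $i$ specified nodes are blocked. By Lemma~\ref{lem:cover},
\[
\E[\,|Y|\mid s,x]\le LH\sum_{i\ge0}H^iq^i=\tfrac98LH.
\]
For each $h\ge0$, at most $H$ members of $C_s$ have depth $L-h$. Each has $H^h$ leaves, and the path from it to one of those leaves has $h+1$ nodes. Hence
\[
\Pr[B\mid s,x]\le\sum_{h\ge0}H\cdot H^hq^{h+1}=\tfrac18.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cube}]
Define
\[
x'=\begin{cases}\emptyset&\text{if $x$ is dense},\\ x\cup\bigcup_{v\in Y}S_v&\text{if $x$ is sparse}.\end{cases}
\]
If $x$ is dense, then $w^t(x)\le RL-\kappa Rk/4=-RL$. So $w^t(x')-w^t(x)\ge RL\ge R/16$.

Now let $x$ be sparse. Passing from $x$ to $x'$ decreases none of the terms $|x\cap S_{t[\ell]}|$, and it raises the total price by at most $\kappa R|Y|$. If $t\ge s$ and $B$ fails, then some $t[\ell]$ lies in $Y$, and its term rises from at most $R/2$ to $R$. Therefore
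\[
w^t(x')-w^t(x)\ge\frac R2\bigl(\mathbf 1[t\ge s]-\mathbf 1[B]\bigr)-\kappa R|Y|.
\]
By Lemmas~\ref{lem:resample}(b) and~\ref{lem:branch},
\[
\E[w^t(x')-w^t(x)\mid x]\ge\frac R2\Bigl(\frac12-\frac18\Bigr)-\frac R{9LH}\cdot\frac98LH=\frac R{16}.
\]
The expected gain is thus at least $R/16$ in both cases. Dividing by $8RL$ and applying Lemma~\ref{lem:resample}(c) gives $\E[\SR(T)]\ge1/(128L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Put $z=\beps\sqrt m\ge1$, $L=\lfloor1/(130\beps)\rfloor\ge1$ and $H=\lceil1+z\rceil\le3z$. Then $R\le1+8\ln27+8\ln z\le28z$. The instance in Proposition~\ref{prop:cube} has
\[
144L^2HR\le\frac{144\cdot84\,z^2}{130^2\beps^2}\le m
\]
leaves. At every horizon $T\le H^L$, the expected swap regret is at least $1/(128L)>\beps\ge\eps$. So $\Ts(\cX,\eps)>H^L\ge(1+z)^L$.

The remaining lower bounds follow from $L\ge1/(260\beps)$, using $z\ge1$ in general and $z\ge m^\gamma$ when $\eps\ge m^{-1/2+\gamma}$. In the latter range $1/\eps^2\le m$, so \eqref{eq:upper} gives $\Ts(m,\eps)\le m^{O(1/\eps)}$.
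\end{proof}

\section{The Exact Exponent}

When $\eps$ is fixed, a second adversary matches Proposition~\ref{prop:upper}, including the constant in the leading term $2/L$.

\begin{theorem}\label{th:exact}
For every $\eps\in(0,2)$ there are constants $c_\eps,C_\eps>0$ such that, for all sufficiently large $m$,
\[
c_\eps\Bigl(\frac m{\log m}\Bigr)^{\lceil2/\eps\rceil-1}\le\Ts(m,\eps)\le C_\eps\,m^{\lfloor2/\eps\rfloor}.
\]
The two exponents agree unless $2/\eps$ is an integer. The lower bound holds in single-stage Bayesian games.
\end{theorem}

\begin{proposition}\label{prop:sharp}
Let $L\ge1$ and $H\ge2$ be integers, and let $\delta\in(0,1)$. There is a single-stage Bayesian strategy set with $O(L^2H\delta^{-2}\log(H/\delta))$ leaves with the following property. For every $T\le H^L$, an oblivious adversary forces every learner to have $\E[\SR(T)]\ge2/L-3\delta$.
\end{proposition}

Here the labels of siblings occupy disjoint sets of types, so a single strategy can agree with all of them. In hindsight, this lets us be right on one more level than the learner in almost every round.

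\paragraph{Instances and adversary.}
Let $A=\lceil2/\delta\rceil$ and $k=\lceil(6/\delta)\ln(8H^L/\delta)\rceil$. The types are $[L]\times[H]\times[k]$, and each has $A$ actions. The number of leaves is $ALHk$, which is within the claimed bound.

Use the tree of rounds from Section~\ref{sec:main}, with labels $g_v$ uniform in $[A]^k$. If $v$ has depth $\ell$ and is the $h$th child of its parent, let
\[
\alpha_v(x)=\frac1k\bigl|\{i\in[k]:x[\ell,h,i]=g_v[i]\}\bigr|.
\]
The utility in round $t$ is
\[
u^t(x)=-1+\frac2L\sum_{\ell=1}^L\alpha_{t[\ell]}(x)\in[-1,1].
\]

\paragraph{Analysis.}
Following the idea behind the time $t_x$ in \citet{DFGSZ}, we record the last time at which a label correlated with $x$ is first revealed:
\[
\tau(x)=\max\{b(v):\alpha_v(x)>\delta\},
\]
with $\tau(x)=0$ if there is no such node.

\begin{lemma}\label{lem:noguess}
For every round $t$, we have $\Pr[\tau(x)\ge t]\le\delta/4$, where the probability is over $\omega$ and $x\sim\pi^t$.
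\end{lemma}

\begin{proof}
The event says that $\alpha_v(x)>\delta$ for some $v\in F_t$. By Lemma~\ref{lem:resample}(a), for each such node $k\alpha_v(x)$ is binomial with mean $k/A\le k\delta/2$. By the Chernoff bound, it exceeds $k\delta$ with probability at most $e^{-k\delta/6}\le\delta/(8H^L)$. There are fewer than $2H^L$ nodes.
\end{proof}

Let $\sigma=\max\{\tau(x),1\}$. Define $\phi(x)$ to be the strategy that plays, on the types $(\ell,h,\cdot)$, the label of the $h$th child of $\sigma[\ell-1]$.

\begin{lemma}\label{lem:gain}
If $\tau(x)<t$, then $u^t(\phi(x))-u^t(x)\ge2/L-2\delta$.
\end{lemma}

\begin{proof}
If $\tau(x)=0$, let $j=0$. Otherwise let $j\le L-1$ be the depth of the lowest common ancestor of $\tau(x)$ and $t$. For $\ell>j$, every leaf below $t[\ell]$ is larger than $\tau(x)$, so $\alpha_{t[\ell]}(x)\le\delta$. Hence $\sum_\ell\alpha_{t[\ell]}(x)\le j+L\delta$.

For $\ell\le j+1$, the node $t[\ell]$ is a child of $\sigma[\ell-1]$, so $\alpha_{t[\ell]}(\phi(x))=1$. The remaining terms are nonnegative, and hence $\sum_\ell\alpha_{t[\ell]}(\phi(x))\ge j+1$. Subtract the two bounds and multiply by $2/L$.
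\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
The gain from $\phi$ is always at least $-2$, which is at least $(2/L-2\delta)-4$. By Lemmas~\ref{lem:noguess} and~\ref{lem:gain}, the expected gain in each round is at least $2/L-2\delta-4\cdot\delta/4=2/L-3\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exact}]
For the lower bound, let $L=\lceil2/\eps\rceil-1$, so that $2/L>\eps$, and let $\delta=(2/L-\eps)/4$. For a sufficiently small constant $c>0$ depending on $\eps$, the instance of Proposition~\ref{prop:sharp} with $H=\lfloor cm/\log m\rfloor$ has at most $m$ leaves. It forces expected swap regret at least $\eps+\delta$ at every horizon up to $H^L$.

For the upper bound, let $L=\lfloor2/\eps\rfloor+1$, so that $2/L<\eps$. Apply Proposition~\ref{prop:upper} with $H=\lceil2m/(\eps-2/L)^2\rceil$.
\end{proof}

\paragraph{A fixed prior over types.}
The dependence on $\eps$ stays exponential even if the type must be uniformly distributed in every round. Indeed, $u^t/H$ above is the average, over all $LHk$ types, of payoffs in $\{-1,0,1\}$. Taking $H=2$ and $\delta=1/(3L)$ gives such a game with $O(L^4)$ leaves, in which the expected swap regret is at least $1/(2L)$ for every $T\le2^L$.

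\section{Further Consequences}

\subsection{Normal-form games}

\begin{corollary}
For a learner with $N$ actions and utilities in $[-1,1]$, the bounds on $\Ts(m,\eps)$ in Theorems~\ref{th:main} and~\ref{th:exact} hold with $m=\lfloor\log_2N\rfloor$. In particular, the optimal number of rounds is $(\log N)^{\Theta(1/\eps)}$ whenever $(\log_2N)^{-1/2+\gamma}\le\eps\le1/130$.
\end{corollary}

\begin{proof}
The upper bounds use only $\ln|\cX|\le m$, and $\ln N\le m$ for large $N$. For the lower bounds, a hard instance has $|\cX|\le2^m\le N$, so there is a surjection $\psi:[N]\to\cX$. Given a learner on $[N]$, feed it the utilities $u^t\circ\psi$ and play the image of its distribution under $\psi$. Every deviation on $\cX$ lifts to a deviation on $[N]$ with the same gain. So this gives a learner on $\cX$ whose swap regret is no larger.
\end{proof}

\subsection{Multi-class calibration}
In round $t$, a forecaster announces a finitely supported distribution $\pi^t$ over forecasts $p\in\Delta([d])$, and then sees an outcome $y^t\in\Delta([d])$. Its calibration error is
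\[
\textsc{Cal}(T)=\frac1T\sum_p\Bigl\|\sum_{t=1}^T\pi^t(p)(y^t-p)\Bigr\|_1.
\]
\citet{FM} achieve error $\eps$ in $d^{O(1/\eps)}$ rounds. The known lower bounds are $d^{\widetilde\Omega(\log(1/\eps))}$, due to \citet{Peng}, and $\exp(\Omega(\min\{d^{1/14},\eps^{-1/6}\}))$, which \citet{FGMS} derive from \citet{DFGSZ}. Our resampling argument, applied to essentially Peng's adversary, shows that the rate of \citet{FM} is optimal.

\begin{theorem}
Put $\beps=\max\{\eps,d^{-1/2}\}$ and assume $\beps\le1/4$. For every $T\le(3\beps^2d)^{\lfloor1/(4\beps)\rfloor}$, an oblivious adversary forces $\E[\textsc{Cal}(T)]>\eps$. In particular, $d^{\Omega(1/\eps)}$ rounds are necessary when $d^{-1/2+\gamma}\le\eps\le1/4$.
\end{theorem}

\begin{proof}
Let $L=\lfloor1/(4\beps)\rfloor$ and $H=\lfloor4\beps^2d\rfloor\ge3\beps^2d$. Then $T\le H^L$ and $d\ge4L^2H$. Give the nodes labels uniform in $[d]$, and let $y^t=\frac1L\sum_\ell e_{g_{t[\ell]}}$, where $e_i$ is the $i$th standard basis vector.

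Run the experiment of Lemma~\ref{lem:resample} with the forecast $p$ in place of $x$. Parts (a) and (b) hold with the same proof. Let $Z=\{g_v:v\in C_s\}$, and write $a(Z)=\sum_{i\in Z}a_i$. Any vector $a$ whose coordinates sum to zero satisfies $\|a\|_1\ge2a(Z)$. Since $s$ and $t$ are independent given $(\omega,p)$,
\[
\E[\textsc{Cal}(T)]=\E\bigl\|\E[y^t-p\mid\omega,p]\bigr\|_1\ge2\,\E[y^t(Z)-p(Z)].
\]
If $t\ge s$, then $y^t(Z)\ge1/L$ by Lemma~\ref{lem:cover}. So $\E[y^t(Z)]\ge1/(2L)$ by part (b). By part (a), $\E[p(Z)]\le LH/d\le1/(4L)$. Therefore $\E[\textsc{Cal}(T)]\ge1/(2L)\ge2\beps>\eps$.
\end{proof}

\section{Conclusion and Future Research}

The algorithms of \citet{PR} and \citet{DDFG} use an optimal number of rounds, up to a constant factor in the exponent, for all $\eps\ge m^{-1/2+\gamma}$. This is so even for single-stage Bayesian games. Two questions about the rate remain.
\begin{enumerate}
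\item What happens when $\eps$ is much smaller than $m^{-1/2}$? At $\eps=1/m$, for instance, we know only that $\exp(\Omega(\sqrt m))\le\Ts\le\exp(O(m))$, where the upper bound is that of \citet{BM}. In Section~\ref{sec:main}, the square root arises because each round rewards items from $L$ nodes while the deviation buys items from about $L$ nodes. We suspect that $\sqrt m$ is the right exponent at inverse-polynomial accuracy, up to logarithmic factors, but we have not proved this.
\item Are the logarithmic factors in Theorem~\ref{th:exact} necessary, and what is the exponent at the threshold values of $\eps$ where $2/\eps$ is an integer?
\end{enumerate}

\end{document}
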